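\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,parskip,float,algorithm,algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\Basic}{Basic}
\DeclareMathOperator{\Supp}{Support}

\title{A Strongly Polynomial Algorithm for\\ All Rational Eisenberg--Gale Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a strongly polynomial algorithm for every rational convex program of Eisenberg--Gale type. Such a program maximizes a budget-weighted sum of logarithms, minus a linear cost, over an explicitly given polyhedron. It is rational if its optimum is rational for all rational budgets, and we assume nothing else about the constraints. We also characterize the rational programs by a series--parallel condition, and show that an LP solver alone solves them in polynomial time.

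Strongly polynomial algorithms for linear Fisher markets, Arctic Auctions and their relatives have been designed one model at a time. Our results show that rationality is enough, and answer two questions of Vazirani for logarithmic objectives. The strongly polynomial bound uses the recent algorithms for linear programming and for $\ell_\infty$-contractions as black boxes.
\end{abstract}

\section{Introduction}

The main result of this paper is a strongly polynomial algorithm for the convex program
\begin{equation}\label{eq:P}
\max\Big\{\sum_{i\in B}w_i\ln u_i-c^\top x\ :\ Ax=b+Gu,\ x\ge0,\ u>0\Big\}
\end{equation}
whenever it is rational. Here $B$ is a set of agents, $w_i>0$ is the budget of agent $i$, and $u_i$ is her utility. We call the data $(A,G,b,c)$ a \emph{market}, and we call the market \emph{rational} if the optimal $u$ is rational for every rational $w$. The form \eqref{eq:P} covers the Eisenberg--Gale program \cite{EG}, the Eisenberg--Gale markets of Jain and Vazirani \cite{JV}, nonsymmetric Nash bargaining over a polyhedron, and the program for the Arctic Auction \cite{CYZ,Vaz25}. Rationality is necessary for an exact algorithm that uses only arithmetic. We prove that it is sufficient for a strongly polynomial one (Theorem~\ref{thm:main}).

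Devanur, Papadimitriou, Saberi and Vazirani \cite{DPSV} gave a combinatorial polynomial algorithm for the linear Fisher market, and Orlin \cite{Orlin} gave a strongly polynomial one. Vazirani \cite{Vaz10} then defined rational convex programs and asked two questions. Can all of them be solved in polynomial time using only an LP solver? And can the algorithms for the other rational programs be made strongly polynomial, as Orlin did for Fisher markets?

Progress has come model by model. V\'egh \cite{Veg16} handled a class of separable convex flow problems, and Garg and V\'egh \cite{GV} handled linear exchange markets. Garg, Taherijam and Vazirani \cite{GTV} extended Orlin's algorithm to the Arctic Auction. Stepwise seller costs were added in polynomial time by Garg, Lock and Vazirani \cite{GLV}, and in strongly polynomial time by Baldwin, Klemperer and Lock \cite{BKL}. Two-agent markets are rational, and are known to be strongly polynomial when the constraint coefficients are small \cite{CDV,Vaz09}. For Arrow--Debreu Nash bargaining and for perfect price discrimination \cite{GoelV}, the concave generalized flow framework \cite{Veg14} gives weakly polynomial bounds.

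Each of these algorithms relies on a graph or on small coefficients, and a general rational market offers neither. The recent strongly polynomial algorithm for linear programming \cite{OAI,LTF} does not settle the matter either. The objective of \eqref{eq:P} is nonlinear, and exponentially many faces may lie arbitrarily close to the optimum.

We first determine what rationality means. Hilbert's irreducibility theorem and a short polyhedral argument show that a market is rational exactly when each of its equilibrium supports is \emph{series--parallel} (Theorem~\ref{thm:char}). This gives a product formula for the basic solution of a support. It also gives stability: changing the budgets by a factor $1+\varepsilon$ changes every utility by a factor at most $(1+\varepsilon)^{2|B|}$. The analysis of a single support is a form of known results of Varchenko \cite{Var}, Brylawski \cite{Bry} and Huh \cite{Huh}, for which we give direct proofs.

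Next we replace the logarithms by piecewise-linear functions, as in \cite{HS}, and introduce the agents in decreasing order of budget. For any market, this yields an exact optimum for slightly perturbed budgets (Theorem~\ref{thm:init}). For a rational market, refining the approximation solves \eqref{eq:P} in polynomial time with an LP solver alone (Theorem~\ref{thm:weak}).

The strongly polynomial algorithm alternates a Newton step with a jump to the basic solution of the support just found. By stability, the error is squared in each round. Because of the jump, each error is a rational function of the input whose complexity does not grow with the round. A counting argument shows that such a sequence reaches zero after polynomially many rounds. This replaces the search for abundant edges, and no combinatorial measure of progress is needed.

The Newton step is a convex quadratic program with arbitrary coefficients. Cui, Li and Miao \cite{CLM} solve such programs when the objective is separable and the constraint coefficients are small, which is not enough here. We therefore supply the subroutine, by adapting the method of \cite{OAI} as described in \cite{LTF}. The search over rescalings, the calibration of minors and the counting argument are ideas from that work.

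The main theorem covers generalized flow markets with production costs, piecewise-linear utilities and disagreement points, and all two-agent markets with arbitrary coefficients (Corollary~\ref{cor:apps}). It has three limitations. It depends on two results from recent preprints, Theorems~\ref{thm:LP} and~\ref{thm:contr}, although Theorems~\ref{thm:char} and~\ref{thm:weak} do not. Its exponent is very large. Finally, it does not address other objectives, or families that are rational only for special budgets.

Section~\ref{sec:prelim} develops basic solutions and characterizes rational markets. Section~\ref{sec:weak} gives the scaling algorithm. Section~\ref{sec:strong} gives the strongly polynomial algorithm and then its subroutine.

\section{Preliminaries}\label{sec:prelim}

Let $B=\{1,\dots,n\}$ and $\Lambda:=2n$. The input consists of $N$ rational numbers of total size $L$. Products and quotients of vectors are taken coordinatewise, $\|\cdot\|$ is the Euclidean norm, and $\log=\log_2$. For positive vectors let $\dist(u,u'):=\max_i|\ln(u_i/u_i')|$.

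\subsection{Markets and optimality conditions}

We assume that \eqref{eq:P} has a feasible point $(u^\circ,x^\circ)$, and that some $y^\circ$ satisfies $A^\top y^\circ\le c$ and $\pi^\circ:=G^\top y^\circ>0$. Both conditions are necessary for an optimum to exist, and both can be tested by linear programming. Define the convex polyhedral function
\begin{equation}\label{eq:phi}
\varphi(u):=\min\{c^\top x: Ax=b+Gu,\ x\ge0\}=\max\{(b+Gu)^\top y: A^\top y\le c\}.
\end{equation}
Its subgradients at $u$ are the vectors $G^\top y$ with $y$ optimal in \eqref{eq:phi}. Since $\varphi(u)\ge b^\top y^\circ+\pi^\circ\cdot u$, program \eqref{eq:P} has an optimum for every real $w>0$. The optimal utility vector $u(w)$ is unique, and
\begin{equation}\label{eq:KKT}
u=u(w)\iff u>0\ \text{ and }\ \pi:=w/u\in\partial\varphi(u).
\end{equation}
Given $u(w)$, an optimal allocation $x$ and optimal prices $y$ with $G^\top y=\pi$ are found by linear programming.

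\subsection{The model of computation}

An operation is an addition, subtraction, multiplication, division or comparison. An algorithm is \emph{strongly polynomial} if it uses $\poly(N)$ operations and all its numbers have size $\poly(L)$. We use the following two results.

\begin{theorem}[{\cite{OAI}; see \cite[Theorem 1]{LTF}}]\label{thm:LP}
A deterministic strongly polynomial algorithm, given a linear program, returns a strictly complementary optimal primal--dual pair or a certificate of infeasibility or unboundedness.
\end{theorem}

\begin{theorem}[{\cite{OAI}; see \cite[Theorem 4.1]{Fea}}]\label{thm:contr}
Suppose that $g:[0,1]^d\to[0,1]^d$ is given by an oracle and satisfies $\|g(p)-g(p')\|_\infty\le(1-\gamma)\|p-p'\|_\infty$. A point $p$ with $\|g(p)-p\|_\infty\le\varepsilon$ can be found deterministically, with time, number of queries and size of queries polynomial in $d$, $\log(1/\gamma)$ and $\log(1/\varepsilon)$.
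\end{theorem}

The next observation lets us treat the two requirements of strong polynomiality separately.

\begin{lemma}\label{lem:two}
Suppose that a problem has (a) an algorithm using $T=\poly(N)$ operations on numbers of unrestricted size, and (b) an algorithm using $\poly(N,\log L)$ operations on numbers of size $\poly(L)$. Then it has a strongly polynomial algorithm.
\end{lemma}
\begin{proof}
Run (b) for the $\poly(N,T)$ operations that suffice when $L\le2^T$. If it has not stopped, then $L>2^T$, and we run (a). An operation at most doubles the largest size, up to an additive constant. Hence the numbers in (a) have size $O(2^TL)=O(L^2)$.
\end{proof}

In (b) we may round a positive number of size $\poly(L)$ down to a power of two. This takes $O(\log L)$ operations, by repeated squaring and binary search on the exponent.

\subsection{Series--parallel pairs and basic solutions}

A \emph{dual pair} on a finite set $E$ consists of affine subspaces $\cA,\cD\subseteq\R^E$ whose direction spaces are orthogonal complements $W$ and $W^\perp$. It is \emph{positive} if each subspace contains a positive vector. For $w>0$ consider the system
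\begin{equation}\label{eq:sys}
u\in\cA,\qquad \pi\in\cD,\qquad u_i\pi_i=w_i\quad(i\in E).
\end{equation}

\begin{lemma}\label{lem:degree}
Every complex solution of \eqref{eq:sys} is real. There is exactly one solution for each open orthant that meets both $\cA$ and $\cD$, and there are no others.
\end{lemma}
\begin{proof}
A complex solution has $\operatorname{Im}u\in W$ and $\operatorname{Im}\pi\in W^\perp$. Thus $0=\operatorname{Im}u\cdot\operatorname{Im}\pi=-\sum_iw_i(\operatorname{Im}u_i)^2/|u_i|^2$, and the solution is real. Its two vectors lie in the same open orthant.

Now take an open orthant meeting both subspaces. After changing signs, it is the positive one. Choose a positive $\pi^0\in\cD$. The positive solutions are the critical points of $\pi^0\cdot u-\sum_iw_i\ln u_i$ on the positive part of $\cA$. This function is strictly convex and coercive, so it has exactly one critical point.
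\end{proof}

The number of solutions, which does not depend on $w$, is the \emph{degree} of the pair.

Suppose that a positive pair satisfies, identically on $\cA$, either $u_j=\gamma$ or $u_j=\gamma u_i$ with $i\ne j$. Then $\gamma>0$, and $W^\perp$ contains $e_j$ or $e_j-\gamma e_i$, respectively. A \emph{parallel step} forgets coordinate $j$ in $\cA$ and intersects $\cD$ with $\{\pi_j=0\}$. In the second case it also replaces $w_i$ by $w_i+w_j$. The result is a dual pair on $E\setminus\{j\}$.

The solutions of the two systems are in bijection. In one direction we drop coordinate $j$, after replacing $\pi_i$ by $\pi_i+\gamma\pi_j$ in the second case. In the other direction we recover $u_j$ from the identity and put $\pi=w/u$. So the step preserves positivity and degree. A \emph{series step} is the same operation with $(\cA,u)$ and $(\cD,\pi)$ exchanged.

\begin{definition}
A positive dual pair is \emph{series--parallel} if series and parallel steps reduce it to the pair on the empty set.
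\end{definition}

\begin{lemma}\label{lem:SP}
A positive dual pair on $B$ has degree one if and only if it is series--parallel. In that case the solution of \eqref{eq:sys} is computable in strongly polynomial time. Each $u_i$ is a positive constant times a product of at most $\Lambda$ factors $(\sum_{j\in X}w_j)^{\pm1}$, where the constant and the sets $X$ do not depend on $w$.
\end{lemma}
\begin{proof}
Steps preserve the degree, and the empty pair has degree one. It therefore suffices to show that a positive pair of degree one on $E\neq\emptyset$ admits a step. Suppose it does not. Then $W$ and $W^\perp$ are both nonzero.

The polyhedron $\cA\cap\R^E_{\ge0}$ is pointed and has dimension $\dim W$, so it has at least $\dim W$ facets. Exactly one coordinate vanishes on each facet, because two such coordinates would be proportional on $\cA$. Let $I$ be the set of these coordinates. Crossing the facet of $i\in I$ shows that $\cA$ meets the open orthant in which only coordinate $i$ is negative. Define $J$ in the same way for $\cD$. Then $|I|\ge\dim W$ and $|J|\ge\dim W^\perp$, and $I\cap J=\emptyset$ because the degree is one.

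So both inequalities are tight and $E=I\cup J$. The two polyhedra are then translated simplicial cones, parametrized by $u_I\ge0$ and by $\pi_J\ge0$. Write $u_J=a+Ku_I$ on $\cA$. Then $\pi_I=a'-K^\top\pi_J$ on $\cD$. Nonnegativity on the two cones gives $K\ge0$ and $K\le0$. Hence $u_J$ is constant on $\cA$, a contradiction.

To solve \eqref{eq:sys}, apply steps until no coordinate is left, and then undo them. Undoing a parallel step sets $u_j=\gamma$ or $u_j=\gamma u_i$. Undoing a series step sets $u_j=w_j/\gamma$, or splits the merged value $u_i'$ into
\[
u_i=u_i'\frac{w_i}{w_i+w_j},\qquad u_j=\frac{u_i'}{\gamma}\cdot\frac{w_j}{w_i+w_j}.
\]
The current budgets are sums of original ones, which gives the product formula. Every intermediate pair arises from the original one by setting some coordinates to zero and forgetting others. So each $\gamma$ is found by Gaussian elimination on the original data, and has polynomial size.
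\end{proof}

\subsection{Rational markets and recovery from the optimal support}

For a set $S$ of columns of $A$ define
\[
\cA_S:=\{u:b+Gu\in\operatorname{im}A_S\},\qquad \cD_S:=\{G^\top y:A_S^\top y=c_S\}.
\]
When both are nonempty, they form a dual pair with $W^\perp=G^\top\ker A_S^\top$. Let $F_S$ be the polyhedron of all pairs $(u,G^\top y)$ such that $b+Gu$ is a nonnegative combination of the columns in $S$, $A^\top y\le c$, and $A_S^\top y=c_S$. Then $F_S\subseteq\cA_S\times\cD_S$, and $\pi\in\partial\varphi(u)$ for all $(u,\pi)\in F_S$.

\begin{definition}
Let $\Supp(u)$ be the support of $x$ in a strictly complementary optimal pair $(x,y)$ of \eqref{eq:phi}. A set $S$ is an \emph{equilibrium support} if $S=\Supp(u(w))$ for some real $w>0$.
\end{definition}

If $S=\Supp(u(w))$, then $(u(w),w/u(w))\in F_S$ by \eqref{eq:KKT} and complementary slackness. In particular $(\cA_S,\cD_S)$ is positive. When this pair is series--parallel, we write $\Basic(S,\cdot)$ for the map from budgets to the vector $u$ that solves \eqref{eq:sys}.

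\begin{theorem}\label{thm:char}
A market is rational if and only if $(\cA_S,\cD_S)$ is series--parallel for every equilibrium support $S$.
\end{theorem}
\begin{proof}
If the condition holds, then $u(w)=\Basic(S,w)$ for $S=\Supp(u(w))$. This vector is rational for rational $w$, by Lemma~\ref{lem:SP}.

Conversely, suppose that the pair of $S=\Supp(u)$, where $u=u(w)$, has degree at least two. Let $(x,y)$ be strictly complementary at $u$. By moving $y$ towards an optimal dual solution with $G^\top y=w/u$, we may assume that $\pi:=G^\top y>0$. Strict complementarity implies that $F_S$ contains a neighborhood of $(u,\pi)$ in $\cA_S\times\cD_S$.

Consider the map $\Phi(u,\pi)=u\pi$ on this $n$-dimensional affine space. If $(\dot u,\dot\pi)$ lies in the kernel of its differential at a positive point, then $0=\dot u\cdot\dot\pi=-\sum_i(\pi_i/u_i)\dot u_i^2$. Thus $\dot u=\dot\pi=0$, and $\Phi$ is a local diffeomorphism there. By \eqref{eq:KKT}, there is a nonempty open set $\Omega$ of budget vectors whose optimal pairs lie in $\cA_S\times\cD_S$.

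The map $\Phi$ is polynomial, dominant and defined over $\Q$. Positive vectors are Zariski dense, so by Lemma~\ref{lem:degree} its generic fiber has at least two points. The image of the rational points is therefore a \emph{thin} subset of $\Q^n$. A thin set contains $o(X^n)$ of the integer points in $[1,X]^n$, and thinness is preserved by birational maps \cite[\S3.1 and Theorem 3.4.4]{Serre}. Substitute $w_i=a_i+1/z_i$, where $a\in\Omega\cap\Q^n$ and the $z_i$ are large integers. This gives a rational $w\in\Omega$ outside the thin set. Then $u(w)$ is irrational, since otherwise $(u(w),w/u(w))$ would be a rational preimage of $w$.
\end{proof}

For example, the Leontief market $u_1+u_3\le1$, $u_2+u_3\le1$ is rational: a parallel step merges agents $1$ and $2$, and a series step merges them with agent $3$. In contrast, let two goods with marginal costs $1$ and $0$ share one unit of capacity, and let each agent want one of them. The pair $\{u_1+u_2=1\}$, $\{\pi_1=\pi_2+1\}$ admits no step, and indeed unit budgets give $u_1=(3-\sqrt5)/2$.

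\begin{corollary}[Stability and recovery]\label{cor:stable}
In a rational market, the following hold for all $w,w'>0$.
\begin{enumerate}
\item $\dist(u(w),u(w'))\le\Lambda\dist(w,w')$.
\item If $S=\Supp(u(w'))$, then $\dist(\Basic(S,w),u(w))\le2\Lambda\dist(w,w')$.
\end{enumerate}
\end{corollary}
\begin{proof}
By the product formula, each map $\Basic(S,\cdot)$ is $\Lambda$-Lipschitz with respect to $\dist$. It agrees with $u(\cdot)$ on the set of budgets for which the solution of \eqref{eq:sys} lies in $F_S$. These finitely many sets are relatively closed and cover the positive orthant.

Follow the segment from $\ln w$ to $\ln w'$. Repeatedly choose a set that contains the current point and a later point, and jump to its last point on the segment. Such a set exists by closedness and finiteness, and no set is used twice. Adding the Lipschitz bounds proves part~1. Part~2 follows from the triangle inequality through $\Basic(S,w')=u(w')$.
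\end{proof}

\section{A scaling algorithm for rational markets}\label{sec:weak}

For $0<\varepsilon\le1$ and an integer $J\geq 1$, put $r_j:=(1+\varepsilon)^j$ and
\[
g_{\varepsilon,J}(r):=\min\Big\{J\varepsilon,\ \min_{-J\le j<J}\big(j\varepsilon-1+r/r_j\big)\Big\}.
\]
This function is concave and nondecreasing. It has value $j\varepsilon$ at $r_j$ for $|j|\le J$, and slope $1/r_j$ on $[r_j,r_{j+1}]$ for $-J\le j<J$. We call $(r_{-J},r_J)$ its \emph{window}. Every supergradient $s$ at a point $r$ of the window satisfies $1\le rs\le1+\varepsilon$. For $a>0$, condition \eqref{eq:KKT} therefore gives the following.
\begin{quote}
$(*)$ If $u$ minimizes $\varphi(u)-\sum_iw_i\,g_{\varepsilon,J}(u_i/a_i)$ over $u\ge0$, and every $u_i/a_i$ lies in the window, then $u=u(w')$ for some $w'$ with $w\le w'\le(1+\varepsilon)w$.
\end{quote}
This minimization is a linear program. The task is to place the windows correctly.

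\subsection{Initialization}

Let $1/\varepsilon$ be a positive integer, $J:=8n^2/\varepsilon$ and $g:=g_{\varepsilon,J}$. Sort the agents so that $w_1\ge\dots\ge w_n$. Once $a_1,\dots,a_{k-1}$ are chosen, define
\[
H_k(u):=\varphi(u)-\sum_{i<k}w_i\,g(u_i/a_i),\qquad h_k:=\min_{u\ge0}H_k(u).
\]
The choice of $a_k$ below is modeled on the max central path of \cite{ADLNV}.

\begin{algorithm}[H]
\caption{\textsc{Initialize}$(w,\varepsilon)$}
\begin{algorithmic}[1]
\For{$k=1,\dots,n$}
\State $\bar a_k\gets\max\{u_k:u\ge0,\ H_k(u)\le h_k+w_k\}$
\State Choose $a_k\in[\bar a_k/2,\bar a_k]$
\EndFor
\State \Return a minimizer of $H_{n+1}$ over $u\ge0$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:init}
In any market, rational or not, \textsc{Initialize} returns $u(w')$ for some $w'$ with $w\le w'\le(1+\varepsilon)w$. This can be done with $\poly(N,1/\varepsilon)$ operations on numbers of size $\poly(L,1/\varepsilon)$.
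\end{theorem}
\begin{proof}
The function $\varphi$ grows at least linearly on $u\ge0$, and $g$ is bounded above. So $h_k$ is attained and $\bar a_k$ is finite. Moving slightly from a minimizer of $H_k$ towards $u^\circ$ shows that $\bar a_k>0$.

Let $u$ be the output, and put $\rho_k:=u_k/a_k$ and $D_k:=H_k(u)-h_k\ge0$. Thus $D_{n+1}=0$. Move from a minimizer of $H_k$ a fraction $w_k/(w_k+D_k)$ of the way to $u$. By convexity, this point is feasible in the program defining $\bar a_k$. Hence
\begin{equation}\label{eq:up}
\rho_k\le2(1+D_k/w_k).
\end{equation}
Evaluating $H_{k+1}$ at a point attaining $\bar a_k$ gives $h_{k+1}\le h_k+w_k$. Therefore
\begin{equation}\label{eq:rec}
D_{k+1}\ge D_k-w_k\,g(\rho_k)-w_k.
\end{equation}
The piece $j=2n/\varepsilon$ has $r_j\ge4^n\ge4n$, so $g(r)\le2n-1+r/(4n)$ for $r\ge0$. With \eqref{eq:up} and \eqref{eq:rec} this gives $D_{k+1}\ge(1-\frac1{2n})D_k-3nw_k$. The budgets are nonincreasing and $(1-\frac1{2n})^n\ge\frac12$. It follows that $D_k\le6n^2w_k$ for every $k$.

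Now \eqref{eq:up} gives $\rho_k\le2+12n^2<r_J$. Also \eqref{eq:rec} gives $g(\rho_k)\ge-6n^2-1>g(r_{-J})$. So every $\rho_k$ lies in the window, and $(*)$ applies.

The algorithm solves $2n+1$ linear programs. With $a_k=\bar a_k$ it is an algorithm of type (a) in Lemma~\ref{lem:two}. For type (b), round $\bar a_k$ down to a power of two. We must check that $|\log a_k|\le\poly(L)$. Choose $u^\circ,x^\circ,y^\circ$ of size $\poly(L)$, and let $\pi=w'/u$. The subgradient inequality and weak duality give
\[
\pi\cdot u^\circ+\pi^\circ\cdot u\le c^\top x^\circ-b^\top y^\circ+\textstyle\sum_iw_i'.
\]
Thus $u_k$ and $\pi_k=w'_k/u_k$ are both at most $2^{\poly(L)}$. Finally, $a_k$ is within a factor $e^{8n^2}$ of $u_k$.
\end{proof}

\subsection{Halving the error}

\begin{theorem}\label{thm:weak}
Every rational market can be solved exactly in polynomial time, using only an LP solver and Gaussian elimination.
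\end{theorem}
\begin{proof}
Let $u^*=u(w)$. We maintain a vector $a$ and a bound $\Delta\le1$ with $\dist(a,u^*)\le\Delta$. The rounded version of \textsc{Initialize} with $\varepsilon=1/\Lambda$ provides these for $\Delta=1$.

In each phase, put $\varepsilon=\Delta/(4\Lambda)$ and $J=20\Lambda$, and solve the linear program in $(*)$. To analyze it, first take $J=\infty$. A minimizer exists by coercivity, and every minimizer is $u(w')$ with $\dist(w,w')\le\varepsilon$. By Corollary~\ref{cor:stable}, every minimizer is then within distance $2\Delta$ of $a$. For $J=20\Lambda$ we have $J\ln(1+\varepsilon)>2\Delta$. So the two convex objectives agree on a neighborhood of this compact set of minimizers, and hence have the same minimizers.

Let $u$ be the minimizer found, and replace $a$ by $\Basic(\Supp(u),w)$. By Corollary~\ref{cor:stable}, its distance from $u^*$ is at most $2\Lambda\varepsilon=\Delta/2$, so we may halve $\Delta$. Both $a$ and $u^*$ are basic solutions, of size $\poly(L)$. Hence $a=u^*$ after $\poly(L)$ phases. We detect this by testing \eqref{eq:KKT}, which is a linear program.
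\end{proof}

\section{A strongly polynomial algorithm}\label{sec:strong}

We now replace the piecewise-linear approximation by a quadratic one. This requires the following subroutine, whose proof occupies Sections~\ref{sec:search}--\ref{sec:calib}.

\begin{theorem}[Subroutine]\label{thm:lcp}
Let $M\in\Q^{d\times d}$ satisfy $x^\top Mx\ge0$ for all $x$, and let $q\in\Q^d$. If the system
\begin{equation}\label{eq:lcp}
x\ge0,\qquad s=Mx+q\ge0,\qquad x\cdot s=0
\end{equation}
has a solution, then one can be found in strongly polynomial time.
\end{theorem}

The KKT conditions of a convex quadratic program take the form \eqref{eq:lcp}, after free variables and equations are split in the usual way.

\subsection{The Newton step and a counting lemma}

For $a>0$, let $\textsc{Newton}(a)$ be the unique minimizer of
\[
\varphi(u)+\frac12\sum_{i\in B}w_i\Big(\frac{u_i}{a_i}-2\Big)^2.
\]
By Theorem~\ref{thm:lcp}, it is computable in strongly polynomial time. By \eqref{eq:KKT}, $\textsc{Newton}(a)=a$ if and only if $a=u(w)$.

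\begin{lemma}[Quadratic convergence]\label{lem:newton}
In a rational market, suppose that $\Delta:=\dist(a,u(w))\le1/(64\Lambda)$. Then $S:=\Supp(\textsc{Newton}(a))$ is an equilibrium support, and
\[
\dist(\Basic(S,w),u(w))\le16\Lambda\Delta^2.
\]
\end{lemma}
\begin{proof}
For $\|z\|_\infty\le2\Delta$, put $w^z_i:=w_i(1-z_i^2)$ and $\Gamma(z):=u(w^z)/a-\mathbf1$. Then $\dist(w^z,w)\le8\Delta^2$. By Corollary~\ref{cor:stable}, $\Gamma$ is continuous and
\[
\dist(u(w^z),a)\le\Delta+8\Lambda\Delta^2\le\tfrac98\Delta.
\]
Hence $\|\Gamma(z)\|_\infty\le2\Delta$, and Brouwer's theorem gives a fixed point $z$.

The vector $u:=u(w^z)=a(\mathbf1+z)$ has the subgradient $w^z/u=w(\mathbf1-z)/a$ of $\varphi$. This is the optimality condition for $\textsc{Newton}(a)$. So $\textsc{Newton}(a)=u(w^z)$, and part~2 of Corollary~\ref{cor:stable} gives the bound.
\end{proof}

Call reals $\lambda_1,\dots,\lambda_k$ \emph{dissociated} if $|\sum_ja_j\lambda_j|\ge1$ for every nonzero $a\in\{0,\pm1\}^k$. A bound of the following kind is proved for minors in \cite{OAI}; see \cite[Section 4.2]{LTF}. We need it for arbitrary short computations.

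\begin{lemma}[Counting]\label{lem:count}
Let $f_1,\dots,f_k$ be nonzero reals. Suppose that each is computed from the same $N$ numbers and the constants $0,1$ by at most $s\ge1$ arithmetic operations. If $\log|f_1|,\dots,\log|f_k|$ are dissociated, then $k=O(N(s+\log N))$.
\end{lemma}
\begin{proof}
Let $\xi\in\R^N$ be the input. By induction on $s$, we have $f_j=P_j(\xi)/Q_j(\xi)$ for integer polynomials of degree at most $2^s$, whose coefficients have absolute sum at most $2^{2^s-1}$. For $X\subseteq\{1,\dots,k\}$ put $P_X:=\prod_{j\in X}P_j\prod_{j\notin X}Q_j$.

The $2^k$ numbers $|P_X(\xi)|$ are nonzero, and any two differ by a factor of at least two. Each therefore exceeds the sum of all smaller ones. So the $2^{2^k}$ subset sums of the polynomials $P_X$ are distinct. These sums have degree at most $k2^s$ and coefficients of absolute value at most $2^{k+k2^s}$. Counting such polynomials gives
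\[
2^k\le(k+k2^s+2)(k2^s+1)^N\le(4k2^s)^{N+1},
\]
and the bound follows.
\end{proof}

\subsection{The algorithm and the main theorem}

\begin{algorithm}[H]
\caption{\textsc{SolveRationalMarket}$(A,G,b,c,w)$}\label{alg:main}
\begin{algorithmic}[1]
\State $a\gets\textsc{Initialize}(w,1/(64\Lambda^2))$
\While{$\textsc{Newton}(a)\ne a$}
\State $S\gets\Supp(\textsc{Newton}(a))$
\State $a\gets\Basic(S,w)$
\EndWhile
\State \Return $a$, with an optimal allocation and prices found by linear programming
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main theorem]\label{thm:main}
For every rational market and all rational budgets, Algorithm~\ref{alg:main} computes exact optimal primal and dual solutions of \eqref{eq:P} in strongly polynomial time.
\end{theorem}
\begin{proof}
Let $u^*=u(w)$, let $a^k$ be the vector after $k$ iterations, and let $\Delta_k:=\dist(a^k,u^*)$. Theorem~\ref{thm:init} and Corollary~\ref{cor:stable} give $\Delta_0\le1/(64\Lambda)$. By Lemma~\ref{lem:newton}, the numbers $\beta_k:=-\log(16\Lambda\Delta_k)$ satisfy $\beta_0\ge2$ and $\beta_{k+1}\ge2\beta_k$, as long as $a^k\ne u^*$.

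For these $k$, define
\[
f_k:=16\Lambda\max_i|a^k_i/u^*_i-1|,\qquad\lambda_k:=-\log f_k.
\]
Then $|\lambda_k-\beta_k|\le1$. Hence $\lambda_2\ge7$, and $\lambda_{k+2}\ge4\lambda_k-5\ge3\lambda_k$ for $k\ge2$. So $\lambda_2,\lambda_4,\lambda_6,\dots$ are dissociated.

For $k\ge1$, both $a^k$ and $u^*$ are basic solutions. Fix their two supports, the outcomes of all comparisons in Lemma~\ref{lem:SP}, and the maximizing index in $f_k$. Then $f_k$ is computed from the input by $s=\poly(N)$ operations, where $s$ does not depend on $k$. By Lemma~\ref{lem:count}, the loop reaches $u^*$ after $\poly(N)$ iterations.

Each iteration is strongly polynomial by Theorems~\ref{thm:LP} and~\ref{thm:lcp} and Lemma~\ref{lem:SP}. The new iterate is computed from $S$ and the original input, so sizes do not accumulate.
\end{proof}

The algorithm needs no proof that the market is rational. Its stopping test is exact, so any output is correct in every market. A run that breaks down or exceeds its time bound shows that the market is not rational.

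To illustrate the theorem, define a \emph{network market} as follows. A directed graph has positive arc gains, finite or infinite arc capacities, and node supplies of either sign. Its nodes include the agents and a money node $0$. At each node $v\ne0$, the supply plus the net inflow must be at least $u_v$ if $v$ is an agent, and at least $0$ otherwise. The objective is $\sum_iw_i\ln u_i$ plus the net inflow at node $0$.

Arcs from goods to agents give linear utilities, and parallel capacitated arcs give piecewise-linear concave ones. Arcs from node $0$ give the refunds of the Arctic Auction and stepwise seller costs. Negative supplies give disagreement points, and intermediate nodes give production in several stages. Network markets thus include nonsymmetric Arrow--Debreu Nash bargaining with piecewise-linear utilities, and perfect price discrimination as formulated in \cite{Veg14}.

\begin{corollary}\label{cor:apps}
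Network markets, and all markets with two agents and $c=0$, can be solved exactly in strongly polynomial time.
\end{corollary}
\begin{proof}
We check rationality. In a network market, take an optimal flow and optimal node prices $y$, with $y_0=1$ and $y_i=w_i/u_i$ for agents. Call an arc free if its flow is strictly between its bounds. The prices at the ends of a free arc have ratio equal to its gain. Let $C$ be a component of the free arcs that contains an agent. The prices in $C$ are positive rational multiples of one another, so they are rational if $0\in C$.

If $0\notin C$, all node constraints in $C$ are tight. Multiply them by the prices and add. The free arcs cancel, leaving $\sum_{i\in C\cap B}w_i=\sum_{v\in C}y_v\beta_v$ with rational $\beta_v$. So the prices in $C$ are again rational, and hence so is $u$.

For two agents and $c=0$, the space $\cD_S$ of an equilibrium support is linear and contains a positive vector. Either it is a line, which permits a series step, or $\cA_S$ is a point. A pair on one coordinate always admits a step, so Theorem~\ref{thm:char} applies.
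\end{proof}

\subsection{The search over rescalings}\label{sec:search}

The rest of the paper proves Theorem~\ref{thm:lcp}. We may assume that $q\ne0$. For the analysis, fix a solution $(x^*,s^*)$ of size $\poly(L)$, and let $I\ne\emptyset$ be the support of $x^*-s^*$. For $i\in I$, let $h_i$ be the sign of $x_i^*-s_i^*$ and let $\alpha_i:=\log|x_i^*-s_i^*|$.

It suffices to find a sign vector that agrees with $h$ on $I$. We then impose $s_i=0$ at its positive entries and $x_i=0$ at the others. This turns \eqref{eq:lcp} into a feasible linear program, which we call the \emph{final LP}.

For $p\in\R^d$ let $\Psi(p):=\max_{i\in I}(\alpha_i-h_ip_i)$. A vector $\sigma\in\{\pm1\}^d$ is \emph{good advice at $p$} if $\sigma_i=h_i$ for every $i\in I$ with $\alpha_i-h_ip_i\ge\Psi(p)-2$. The next lemma holds for arbitrary $I\neq\emptyset$, $h$ and $\alpha$.

\begin{lemma}[Search]\label{lem:search}
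There is a procedure that, given an integer $R\ge2$, asks for advice at rational points and returns a sign vector, in time $\poly(d,\log R)$. If all advice is good and $\max\alpha-\min\alpha\le R-2$, then the output agrees with $h$ on $I$.
\end{lemma}
\begin{proof}
We run the algorithm of Theorem~\ref{thm:contr} on the cube $[-R,R]^d$, and construct its map as the queries arrive. Suppose that the earlier queries $p^t$ have been assigned values $f(p^t)$, and that $f$ is nonexpansive in $\ell_\infty$ on these points. At a new query $p$ with advice $\sigma$, let $f_i(p)$ be the point nearest to $p_i+\sigma_i$ in
\[
\bigcap_t\Big[f_i(p^t)-\|p-p^t\|_\infty,\ f_i(p^t)+\|p-p^t\|_\infty\Big].
\]
The intervals meet pairwise, so this set is nonempty, and $f$ remains nonexpansive. We answer with $(1-\frac1{4R})\bar f(p)$, where $\bar f$ is $f$ with each coordinate clipped to $[-R,R]$.

A real $1$-Lipschitz function on a subset of a metric space extends to the whole space. So at all times our answers are those of some contraction of the cube. The algorithm, run with tolerance $1/4$, therefore stops within its time bound at a point $p$. We define $f(p)$ by the same rule. Then $\|\bar f(p)-p\|_\infty\le1/2$, and we output the signs of $p$.

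Assume that all advice is good. We claim that at every point $p$ where $f$ was defined,
\begin{equation}\label{eq:inv}
h_if_i(p)\ge\alpha_i-\Psi(p)+1\qquad(i\in I).
\end{equation}
By the definition of good advice, $h_i(p_i+\sigma_i)$ satisfies this bound. If $h_if_i(p)$ is smaller than that number, then it equals $h_if_i(p^t)+\|p-p^t\|_\infty$ for some $t$. The bound then follows by induction, because $\Psi$ is $1$-Lipschitz.

At the final point, let $i$ attain $\Psi(p)$. By \eqref{eq:inv}, $h_i\bar f_i(p)\ge\min\{R,h_ip_i+1\}$. This forces $h_ip_i\ge R-\frac12$, so $\Psi(p)\le\max\alpha-R+\frac12$. Hence $h_jp_j\ge\alpha_j-\Psi(p)>0$ for all $j\in I$.
\end{proof}

\subsection{Computing advice}

\begin{lemma}[Advice]\label{lem:advice}
There are a power of two $\delta=2^{-\Theta(d)}$ and a procedure that returns good advice at any $p\in\R^d$ in time $\poly(d)$. It accesses $M$, $q$ and $p$ only in the following two ways.
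\begin{enumerate}
\item It names a minor $f$ of $[-M\ \ \mathrm{Id}\ \ q]$ and learns its sign. If $f\ne0$, an arbitrary real $\ell_f$ with $|\ell_f-\log|f||\le\delta$ is fixed.
\item It asks for the sign of $\ell_f-\ell_{f'}\pm p_i\pm p_j+k\delta$, for an integer $k$ with $|k|\le\delta^{-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Rescale by $x_i'=2^{-p_i}x_i$ and $s_i'=2^{p_i}s_i$. This preserves $x\cdot s$. The equation $s-Mx=q$ becomes $A'(x',s')=q$, where $A'$ is a column scaling of $[-M\ \ \mathrm{Id}]$. Let $v^*$ be the value of $x'-s'$ at the fixed solution, so that $|v^*_i|=2^{\alpha_i-h_ip_i}$ for $i\in I$. We must find the sign of every $v_i^*$ with $|v_i^*|\ge\|v^*\|_\infty/4$.

\emph{A bounded tableau.} For $r=1,\dots,d$, choose a column $j_r$ that maximizes, within a factor two, the absolute minor of $A'$ on rows $1,\dots,r$ and columns $j_1,\dots,j_r$. The permitted tests suffice for this. Gaussian elimination with these pivots produces rows with pivot $1$ and entries of absolute value at most $2$. Back substitution then gives an equivalent system $T_xx'+T_ss'=t$. The matrix $T=[T_x\ T_s]$ contains an identity matrix and has entries of absolute value at most $3^d$.

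By Cramer's rule, each nonzero entry of $T$, and each ratio of nonzero entries of $t$, has the form $\pm2^{\pm p_i\pm p_j}f/f'$. Binary search with the permitted tests therefore approximates $T$ and $t/\|t\|_\infty$ within $2^{O(d)}\delta$.

\emph{A fixed-point equation.} If $A'(x',s')=0$, then $\|x'+s'\|^2-\|x'-s'\|^2=4x'\cdot s'\ge0$. It follows that $Z:=T_x-T_s$ is invertible, and that the system can be written as
\[
x'-s'=C(x'+s')+\beta,\qquad C:=-Z^{-1}(T_x+T_s),\quad \beta:=2Z^{-1}t,\quad\|C\|\le1.
\]
In particular, $v^*=C|v^*|+\beta$. We have $Z^{-1}T=\frac12[\mathrm{Id}-C,\ -\mathrm{Id}-C]$, and $Z^{-1}$ is a submatrix of this matrix. So $\|Z^{-1}\|\le\sqrt d$, while $\|Z\|\le2^{O(d)}$. Multiply $\beta$ and $v^*$ by a common positive scalar so that $1\le\|\beta\|\le2$. We then know $C$ and $\beta$ within $2^{O(d)}\delta$, and $\nu:=\|v^*\|\ge\|\beta\|/2\ge\frac12$.

\emph{Regularization.} Let $K:=41d^2$ and $\theta:=K^{-2}$. For $\eta>0$, let $(m,v)$ be the unique solution of
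\[
v=(1-\theta)Cm+\beta,\qquad m_i=\max\{\eta,|v_i|\}.
\]
It exists because these equations define a $(1-\theta)$-contraction in $m$. Note that $\|m\|^2\le\|v\|^2+d\eta^2$. Expanding $\|v-v^*\|^2\le\big\|(1-\theta)m-|v^*|\big\|^2$ gives
\begin{equation}\label{eq:key}
2\sum_i\big(m_i|v_i^*|-v_iv_i^*\big)\le d\eta^2-\theta\|m\|^2+2\theta\|m\|\nu.
\end{equation}
Every term on the left is nonnegative. Consequently,
\begin{equation}\label{eq:large}
\|m\|\ge2dK\eta\quad\Longrightarrow\quad\|m\|\le4\nu.
\end{equation}
By convexity, $\|v\|^2\le(1-\theta)\|m\|^2+\|\beta\|^2/\theta$. Thus $\|m\|\le2K^2+dK\eta$, which is at most $2dK\eta$ once $\eta\ge2K$.

Try $\eta=1/K,\,2/K,\,4/K,\dots$. For each value, approximate $m$ and $v$ within $\eta/2$ by $\poly(d)$ rounded iterations of the contraction. This is possible for a suitable $\delta=2^{-\Theta(d)}$. Stop at the first $\eta$ for which the computed $m$ has norm at most $\frac52dK\eta$, and return the signs $\sigma$ of the computed $v$. We stop with $\eta\le4K$ and $\|m\|\le3dK\eta$.

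We also have $\eta\le4\nu/K$. For the first trial this follows from $\nu\ge\frac12$. Otherwise it follows from \eqref{eq:large}, applied to the preceding trial.

If $i\in I$ and $\sigma_i\ne h_i$, then $h_iv_i\le\eta/2$ while $m_i\ge\eta$. So \eqref{eq:key} gives $\eta|v_i^*|\le d\eta^2+6d\eta\nu/K$. Therefore $|v_i^*|\le10d\nu/K<\|v^*\|_\infty/4$, as required.
\end{proof}

\subsection{Calibration and proof of the subroutine theorem}\label{sec:calib}

The two preceding lemmas leave a dependence on $\log L$. To remove it, we replace the logarithms of the minors by short substitutes. Call $z,\tilde z\in\R^k$ \emph{$T$-equivalent} if $a\cdot z$ and $a\cdot\tilde z$ have the same sign for all $a\in\Z^k$ with $\|a\|_\infty\le T$. Call a rational vector \emph{short} if its size is $\poly(d)$. We use two classical algorithms.

The algorithm of Frank and Tardos \cite{FT} finds an integer vector of size $\poly(k,\log T)$ that is $T$-equivalent to $z$. In each of at most $k$ rounds, it approximates $z/\|z\|_\infty$ by a vector $z'/Q$ with $z'$ and $Q$ integral, and continues with a positive multiple of $Qz-\|z\|_\infty z'$. It therefore needs only the signs of integer linear forms in $z$, with coefficients of size $\poly(k,\log T)$. When the entries of $z$ are logarithms of known numbers, repeated squaring gives each such sign in polynomially many operations.

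Babai's algorithm \cite{Bab} takes a rational lattice of rank $k$ and a rational target. In polynomial time, it finds a lattice point whose distance from the target is at most $2^k$ times the minimum.

\begin{lemma}[Extension]\label{lem:ext}
Let $T^+:=(d+1)!\,T^{d+1}$, and let $z,\tilde z$ be $T^+$-equivalent. For every $\alpha\in\R^d$ there is $\tilde\alpha\in\R^d$ such that $(z,\alpha)$ and $(\tilde z,\tilde\alpha)$ are $T$-equivalent.
\end{lemma}
\begin{proof}
The requirement on $\tilde\alpha$ is a finite system of inequalities $a\cdot\tilde z+a'\cdot\tilde\alpha>0$ or $\ge0$, with integer coefficients bounded by $T$. Suppose that it is infeasible. By Motzkin's theorem, some nonnegative combination cancels the vectors $a'$ and yields a false inequality.

The multipliers can be taken on an extreme ray of the cone of cancelling combinations. By Cramer's rule, they are then at most $d+1$ integers, each at most $d!\,T^d$. So the false inequality concerns the sign of $a^*\cdot\tilde z$, where $a^*$ is integral and $\|a^*\|_\infty\le T^+$. It is equally false for $z$. This is impossible, since $\alpha$ satisfies the same system with $z$ in place of $\tilde z$.
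\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lcp}]
We give the two algorithms required by Lemma~\ref{lem:two}.

\emph{Algorithm (b).} Compute each requested minor by Gaussian elimination. Find its binary exponent and its leading $O(d)$ bits, and from these a rational $\ell_f$. This takes $\poly(d,\log L)$ operations on numbers of size $\poly(L)$. Run Lemma~\ref{lem:search} with the advice of Lemma~\ref{lem:advice} for $R=2,4,8,\dots$, until the final LP is feasible. Since $|\alpha_i|\le\poly(L)$, this takes $O(\log L)$ trials.

\emph{Algorithm (a): encoding the minors.} Maintain a dissociated list $\lambda=(\lambda_1,\dots,\lambda_k)$ of logarithms of absolute minors, initially empty. Each entry is stored through its minor. By Lemma~\ref{lem:count}, $k\le k_0=\poly(d)$. Put $K_0:=2^{k_0}(k_0+1)$.

When a nonzero minor $f$ is requested, let $\lambda_f:=\log|f|$. Compute a short vector $(1,\mu,\mu_f)$ that is $K_0$-equivalent to $(1,\lambda,\lambda_f)$. Apply Babai's algorithm to the lattice $\{(a,a\cdot\mu):a\in\Z^k\}$ and the target $(0,\mu_f)$, and let $a$ be the result. Test whether
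\begin{equation}\label{eq:decode}
\|a\|_\infty\le K_0\qquad\text{and}\qquad|\mu_f-a\cdot\mu|\le K_0.
\end{equation}
If $(\lambda,\lambda_f)$ is not dissociated, some lattice point is within $\sqrt{k+1}$ of the target, and so \eqref{eq:decode} holds. Therefore, if \eqref{eq:decode} fails, we may append $\lambda_f$ to the list. We do so and restart the search. This happens at most $k_0$ times.

If \eqref{eq:decode} holds, then $|\lambda_f-a\cdot\lambda|\le K_0$ by equivalence. Binary search finds an integer $a_0$ with $|a_0|\le K_0/\delta$ such that
\[
\ell_f:=a_0\delta+a\cdot\lambda
\]
is within $\delta$ of $\lambda_f$. With these values, every test in Lemma~\ref{lem:advice} is the sign of an integer form in $(\delta,\lambda,p)$ with coefficients at most $T:=3K_0/\delta^2$. Whether given advice is good at $p$ is decided by the signs of integer forms in $(\delta,\alpha,p)$ with the same bound.

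\emph{Algorithm (a): the search.} At each start, compute a short vector $(\delta,\tilde\lambda)$ that is $(T^+)^+$-equivalent to $(\delta,\lambda)$. By Lemma~\ref{lem:ext}, there is $\tilde\alpha$ such that $(\delta,\lambda,\alpha)$ and $(\delta,\tilde\lambda,\tilde\alpha)$ are $T^+$-equivalent. The conditions on $\tilde\alpha$ are linear inequalities in at most $d$ variables, each with short coefficients. So $\tilde\alpha$ can be chosen short. We do not know $\tilde\alpha$, but we do know an integer $R=2^{\poly(d)}$ with $\max\tilde\alpha-\min\tilde\alpha\le R-2$.

Run Lemma~\ref{lem:search} with this $R$. At a query $\tilde p$, run the procedure of Lemma~\ref{lem:advice}, using $\tilde p$ in place of $p$ and $a_0\delta+a\cdot\tilde\lambda$ in place of $\ell_f$. By Lemma~\ref{lem:ext} in the reverse direction, there is a real vector $p$ such that
\[
(\delta,\lambda,\alpha,p)\quad\text{and}\quad(\delta,\tilde\lambda,\tilde\alpha,\tilde p)\quad\text{are $T$-equivalent.}
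\]
Unless a restart occurs, the procedure therefore behaves exactly as it would at $p$ with the values $\ell_f$. Its output is good advice at $p$ for $\alpha$, and by the same equivalence it is good advice at $\tilde p$ for $\tilde\alpha$.

Lemma~\ref{lem:search}, applied to $(I,h,\tilde\alpha)$, shows that the run without a restart returns a sign vector agreeing with $h$ on $I$. The final LP then solves \eqref{eq:lcp}. The total number of operations is $\poly(d)$.
\end{proof}

\end{document}
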